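\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\W}{\mathbb{W}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\T}{\otimes}
\DeclareMathOperator{\ch}{ch}
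\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exp}{Exp}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\begin{document}

\title[Weyl modules for Kac--Moody algebras]{Weyl modules and $q$-Whittaker functions for Kac--Moody algebras, and centers of cyclotomic quiver Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the current algebra attached to any symmetrizable Cartan matrix, we prove that global Weyl modules are free over their highest weight algebras and that their graded characters are given by the $q$-Whittaker function. The same argument proves the center conjecture for cyclotomic quiver Hecke algebras, in every symmetrizable type and over every field.
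\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\fg$ be the Kac--Moody algebra of a symmetrizable Cartan matrix $(a_{ij})_{i,j\in I}$. Choose positive integers $d_i$ so that $(\al_i,\al_j)=d_ia_{ij}$ is symmetric, with $d_i=1$ in the symmetric case. Put $\N[I]=\bigoplus_i\Z_{\ge0}\al_i$, and write $\la_i=\langle\al_i^\vee,\la\rangle$ for a dominant weight $\la$. For $i\ne j$ fix a polynomial
\[
Q_{ij}(z,w)=Q_{ji}(w,z)
\]
that is homogeneous of degree $-(\al_i,\al_j)$ for $\deg z=d_i$, $\deg w=d_j$, and contains $z^{-a_{ij}}$ with nonzero coefficient. In the symmetric case the \emph{standard} choice is $\pm(z-w)^{-a_{ij}}$. Define operators on $\C[t]$ by $\kappa_{ii}=2$ and $(\kappa_{ij}\vp)(w)=-\sum_{Q_{ij}(z,w)=0}\vp(z)$, the roots $z$ being counted with multiplicity.

The \emph{current algebra} $\fL$ is the complex Lie algebra with generators $e_i(\vp)$, $h_i(\vp)$, $f_i(\vp)$, linear in $\vp\in\C[t]$, and relations
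\begin{gather*}
[h_i(\vp),h_j(\chi)]=0,\qquad [e_i(\vp),f_j(\chi)]=\de_{ij}h_i(\vp\chi),\\
[h_i(\vp),e_j(\chi)]=e_j(\chi\,\kappa_{ij}\vp),\qquad [h_i(\vp),f_j(\chi)]=-f_j(\chi\,\kappa_{ij}\vp),\\
[e_i(\vp),e_i(\chi)]=[f_i(\vp),f_i(\chi)]=0,\\
(\ad e_i(1))^{1-a_{ij}}e_j(\chi)=(\ad f_i(1))^{1-a_{ij}}f_j(\chi)=0\quad(i\ne j).
\end{gather*}
It is graded, with $e_i(t^r),h_i(t^r),f_i(t^r)$ in degree $d_ir$. For the standard choice $\kappa_{ij}=a_{ij}$. One then gets $\fg\T\C[t]$ in finite $ADE$ type, and the toroidal relations of \cite{MRY} with nonnegative modes in affine $ADE$ type. In finite non-simply-laced type these are relations of a twisted current algebra. In general $\fL$ is larger than $\fg\T\C[t]$; see Corollary~\ref{C:kac}.

The \emph{global Weyl module} $\W(\la)$ is generated by a vector $v$ with
\[
e_i(\vp)v=0,\qquad h_i(1)v=\la_iv,\qquad f_i(1)^{\la_i+1}v=0 .
\]
The \emph{local Weyl module} $W(\la)$ is its quotient by the relations $h_i(t^r)v=0$, $r>0$. For $\be=\sum\be_i\al_i\in\N[I]$, take $\be_i$ variables of color $i$ and degree $d_i$ for each $i$. Let $S_\be$ be the ring of polynomials that are symmetric in each color. Put $\om_{ii}(z,w)=(z-w)^2$ and $\om_{ij}=Q_{ij}^{-1}$ for $i\neq j$.

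\begin{mainthm}\label{T:A}
Let $\la,\la'$ be dominant weights.
\begin{enumerate}
\item The highest weight space of $\W(\la)$ is a polynomial algebra $A(\la)$ on generators of degrees $d_ir$, where $i\in I$ and $1\le r\le\la_i$. Every weight space of $\W(\la)$ is a free $A(\la)$-module of finite rank. (Theorem~\ref{T:struct} and Proposition~\ref{P:weyl})
\item The modules $W(\la+\la')$ and $W(\la)\T W(\la')$ have the same weight multiplicities. (Proposition~\ref{P:tensor})
\item The linear forms on $W(\la)_{\la-\be}$ are exactly the maps
\[
f_{i_1}(\vp_1)\cdots f_{i_n}(\vp_n)v\longmapsto
\Res\Big(g(z)\prod_a\frac{\vp_a(z_a)}{z_a^{\la_{i_a}}}\prod_{a<b}\om_{i_ai_b}(z_a,z_b)\Big),\qquad g\in S_\be .
\]
Here $\Res$ is the coefficient of $(z_1\cdots z_n)^{-1}$ in the expansion for $|z_1|\gg\dots\gg|z_n|$. (Theorem~\ref{T:struct})
\end{enumerate}
\end{mainthm}

For $\fg\T\C[t]$ with $\fg$ finite-dimensional, parts (1) and (2) are the Chari--Pressley conjecture, settled in \cite{CP,CL,FL,Nao}. That theorem is the base of the induction by which Feigin, Makedonskyi and Orr \cite{FMO} prove freeness of their generalized Weyl modules. Its proofs in general type rest on affine Demazure modules and level-zero crystals, and these have no counterpart when $\fg$ is infinite-dimensional. For toroidal algebras, Weyl modules go back to \cite{CLe}, and the level one modules were computed in \cite{Ko}. To our knowledge Theorem~\ref{T:A} is new at higher level and in indefinite type.

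To state the character formula, put $(q)_\ga=\prod_i\prod_{r=1}^{\ga_i}(1-q^{d_ir})$ for $\ga\in\N[I]$, and define $(q)_\la$ in the same way from the numbers $\la_i$. Define $J_\ga\in\Q(q)[[X^{-\al_i}:i\in I]]$ by $J_0=1$ and
\begin{equation}\label{E:rec}
J_\ga=q^{-(\ga,\ga)/2}X^{-\ga}\sum_{0\le\ga'\le\ga}\frac{J_{\ga'}}{(q^{-1})_{\ga-\ga'}},
\qquad\text{and set}\qquad
\Om_\la=\sum_{\ga\in\N[I]}q^{(\la,\ga)}J_\ga .
\end{equation}
Up to inverting the variables, this is the fermionic recursion of \cite{FFJMM,BF1}. In finite type its solution is the eigenfunction of the $q$-Toda operators. The recursion makes sense for every $\fg$, and we call $\la\mapsto X^\la\Om_\la$ the \emph{$q$-Whittaker function} of $\fg$.

\begin{mainthm}[Theorem~\ref{T:whitt}]\label{T:B}
The graded characters of Weyl modules are
\[
\ch W(\la)=X^\la\,\frac{\Om_\la}{\Om_0},\qquad \ch\W(\la)=\frac{\ch W(\la)}{(q)_\la}.
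\]
In particular they do not depend on the polynomials $Q_{ij}$.
\end{mainthm}

In finite type the link between Weyl modules and $q$-Whittaker functions is due to \cite{BF2}, and \cite[Theorem~B]{FMO} is its nonsymmetric refinement. We treat neither nonsymmetric analogues nor untwisted current algebras of nonsymmetric Cartan matrices.

The data $(Q_{ij},\la,\be)$, now over any field $\kk$, also define the cyclotomic quiver Hecke algebra $R^\la_\be$ of Khovanov--Lauda and Rouquier \cite{KL,R}. The ring $S_\be$ maps to its center, and the \emph{center conjecture} asserts that this map is onto.

\begin{mainthm}[Theorem~\ref{T:center}]\label{T:C}
The center conjecture holds for every symmetrizable Cartan matrix, all $Q_{ij}$, $\la$, $\be$, and every field $\kk$. In particular $R^\la_\be$ is zero or indecomposable. With the usual grading halved, the cocenter of $R^\la_\be$ has graded dimension $[X^{-\be}](\Om_\la/\Om_0)$. For $\kk=\C$ the cocenter is isomorphic to $W(\la)_{\la-\be}$.
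\end{mainthm}

The idea of comparing cocenters with Weyl modules is due to Shan--Varagnolo--Vasserot \cite{SVV} and Beliakova--Habiro--Lauda--Webster \cite{BHLW}. Their work and \cite{We} give Theorem~\ref{T:C} in finite $ADE$ type and characteristic zero. For centers of cyclotomic Hecke algebras, which correspond to type $A$, see \cite{Br,HS}. For an arbitrary quiver without loops we deduce that the center is the cohomology ring of the Nakajima quiver variety (Corollary~\ref{C:quiver}). This also reproves, with complex coefficients, the Kirwan surjectivity theorem of \cite{MN} for these quivers.

The method is to adjoin negative modes to the Weyl module. The dual of the enlarged module is a space of rational functions. We filter it by partitions, following Feigin--Stoyanovsky \cite{FS} and Ardonne--Kedem \cite{AK}. Products of level one functions fill every step of the filtration, an idea we take from Georgiev \cite{G}. All products with more than one factor vanish on the Weyl module, and this gives Theorem~\ref{T:A}(3). The main difficulty is to show that adjoining negative modes kills nothing. We prove this by a depth argument (Theorem~\ref{T:loc}). For related work on deformed shuffle algebras see \cite{NSS,MW}.

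Section~\ref{S:shuffle} sets up the algebras and the filtration. The structure theorems are proved in \S\ref{S:weyl}, the character formula in \S\ref{S:whitt}, and the center conjecture in \S\ref{S:klr}. An example for $\widehat{\fsl}_2$ is worked out in \S\ref{S:A1}.

\section{Shuffle algebras and correlation functions}\label{S:shuffle}

Here we build a divided power version of the negative half of $\fL$ and analyze its modules with negative modes. Until \S\ref{SS:lie} we work over an arbitrary field $\kk$. The word \emph{weight} refers to the grading by $\N[I]$, and \emph{degree} to the polynomial grading. For a graded space $N$, we let $N^*$ be the span of the linear forms supported in a single weight and degree.

\subsection{Symmetric polynomials}
Let $\Ga_n\subset\hG_n$ be the symmetric polynomials and the symmetric Laurent polynomials in $z_1,\dots,z_n$. We write $g\cdot x$ for the pointwise product. The sums $\Ga=\bigoplus_n\Ga_n$ and $\hG=\bigoplus_n\hG_n$ are commutative and cocommutative Hopf algebras. The product is the shuffle product $xy=\sum_{A\sqcup B}x(z_A)y(z_B)$. The coproduct is given by the inclusions $\hG_n\subset\hG_p\T\hG_{n-p}$, and the antipode $\mathsf s$ is $(-1)^n$ on $\hG_n$. In characteristic zero, $\Ga$ is the symmetric algebra of $\Ga_1=\kk[z]$.

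Let $m_{\mathbf r}$ be the monomial symmetric function of a multiset $\mathbf r$ of integers. The $m_{\mathbf r}$ with all entries negative form a basis of $\hG$ over $\Ga$. Let $F^N_n\subset\hG_n$ be spanned by the $m_{\mathbf r}$ with $\max\mathbf r\ge N$. It is stable under pointwise multiplication by $\Ga_n$. The sum $\bigoplus_nF^N_n$ is the shuffle ideal generated by the $(z_1\cdots z_p)^s$ with $p\ge1$ and $s\ge N$. The quotient $\hG_n/F_n^N$ is finite-dimensional in each degree and vanishes in large degree.

Let $C$ be a commutative algebra and let $P\in C[u]$ have degree $m$ and invertible leading coefficient. Put $D_k(u)=\prod_{a\le k}(u-z_a)$. Let $\cI_k(P)\subset\Ga_k\T C$ be the ideal, for the pointwise product, generated by the coefficients of the negative powers of $u$ in the expansion of $P/D_k$ at $u=\infty$. These coefficients are
\begin{equation}\label{E:gen}
\vp_r=\sum_{a=1}^k\frac{z_a^rP(z_a)}{\prod_{b\ne a}(z_a-z_b)},\qquad r\ge0.
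\end{equation}
Thus $G_k(P)=(\Ga_k\T C)/\cI_k(P)$ is the largest quotient over which $D_k$ divides $P$. Put $\cI(P)=\bigoplus_k\cI_k(P)$.

\begin{lem}\label{L:gr}
\begin{enumerate}
\item $G_k(P)$ is a free $C$-module of rank $\binom mk$.
\item $\cI(P)$ is a shuffle ideal, and it contains $P(z_1)\cdots P(z_k)$ for $k\ge1$.
\item $\Delta\cI(P'P'')\subset\cI(P')\T\Ga+\Ga\T\cI(P'')$.
\item If $\vp\in\cI_k(P)$, then $\vp\prod_{a<b}(z_a-z_b)\in\sum_aP(z_a)\,C[z_1,\dots,z_k]$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) and (2) we may assume by base change that $P=\prod_b(u-\zeta_b)$ and that $C$ is the ring of symmetric polynomials in $\zeta_1,\dots,\zeta_m$. Then $z_a\mapsto\zeta_a$ identifies $G_k(P)$ with the polynomials symmetric in the first $k$ and in the last $m-k$ variables. This gives (1). It also shows that $\cI_k(P)$ consists of the polynomials vanishing on all $k$-subsets of $\{\zeta_b\}$, which gives (2). Part (3) holds because a divisor of $P'$ times a divisor of $P''$ divides $P'P''$. Part (4) follows from \eqref{E:gen}.
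\end{proof}

\subsection{The algebra $U$}
Let $T$ and $\hT$ be the free products of copies $\Ga^i$ and $\hG^i$ of these Hopf algebras, for $i\in I$. The space $\hG^i_n$ has weight $n\al_i$, and its variables have color $i$.

A \emph{word} is a sequence of blocks $[i_1^{n_1},\dots,i_r^{n_r}]$. A Laurent polynomial $x\in\hG_{n_1}\T\dots\T\hG_{n_r}$ defines by multiplication an element $x[i_1^{n_1},\dots,i_r^{n_r}]\in\hT$. The space $\hT_\be$ is the direct sum of these tensor products over the \emph{reduced} words of weight $\be$, those in which adjacent blocks have different colors.

The ring $S_\be$ acts on $\hT_\be$ by pointwise multiplication. Products, coproducts and antipodes are linear over these rings through the inclusions $S_{\be+\ga}\subset S_\be\T S_\ga$. The module $T_\be$ is finitely generated, and $\hT_\be=T_\be[\pi_\be^{-1}]$, where $\pi_\be$ is the product of all variables.

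Write $\ad(x)y=\sum x_{(1)}y\,\mathsf s(x_{(2)})$. Then $\ad(x)(y'y'')=\sum\ad(x_{(1)})(y')\ad(x_{(2)})(y'')$, and
\begin{equation}\label{E:hopf}
xy=\sum\ad(x_{(1)})(y)\,x_{(2)},\qquad yx=\sum x_{(1)}\ad(\mathsf sx_{(2)})(y).
\end{equation}
For $i\ne j$ and $\vp=\sum x\T y\in\hG^i_k\T\hG^j_l$ put
\[
\ad\vp=\sum\ad(x)y=\sum_{p=0}^k(-1)^p\,\vp[i^{k-p},j^l,i^p].
\]
Let $P^l_{ij}(u)=\prod_{b=1}^lQ_{ij}(u,w_b)\in\Ga^j_l[u]$. We define $U$ as the quotient of $T$ by the relations
\begin{equation}\label{E:rel}
\ad\vp=0,\qquad\vp\in\cI_k(P^l_{ij}),\quad i\ne j,\quad k,l\ge1 .
\end{equation}
For $k=l=1$ they say that $Q_{ij}$ annihilates the commutator of the colors $i$ and $j$. Put $\hU_\be=U_\be[\pi_\be^{-1}]$. Then $\hU=\bigoplus_\be\hU_\be$ is the quotient of $\hT$ by the localized relations. The map $\ad$ commutes with coproducts by cocommutativity. By Lemma~\ref{L:gr}(3), both $U$ and $\hU$ are therefore Hopf algebras, connected for the weight grading.

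For dominant $\la$ let $A(\la)=\kk[c_{i,r}:i\in I,\ 1\le r\le\la_i]$ with $\deg c_{i,r}=d_ir$, and let $P_i(u)=u^{\la_i}+\sum_rc_{i,r}u^{\la_i-r}$. Define
\begin{gather*}
\M(\la)=(U\T A(\la))\Big/\sum_iU\,\cI(P_i),\qquad M(\la)=U\Big/\sum_iU\,\cI(u^{\la_i}),\\
\hM(\la)=\hU\T_UM(\la),
\end{gather*}
where the $i$-th ideal is taken in color $i$. Their weight spaces are $S_\be$-modules, and their generators are denoted $v$. Note that $\hM(0)=\hU/\hU U_+$, where $U_+$ is the augmentation ideal.

\subsection{Level one forms}
Number the variables of a reduced word from left to right, and let $i_a$ be the color of $z_a$. Define a linear form on $\hT$ by
\begin{equation}\label{E:psi}
\psi(x[\,\cdots])=\Res\Big(x(z)\prod_{\substack{a<b\\ \text{same block}}}z_a(z_a-z_b)\prod_{\substack{a<b\\ \text{different blocks}}}\om_{i_ai_b}(z_a,z_b)\Big).
\end{equation}
Each $Q_{i_ai_b}(z_a,z_b)^{-1}$ is expanded in nonnegative powers of $z_b$.

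\begin{lem}\label{L:psi}
Formula \eqref{E:psi} holds for all words, and $\psi$ factors through $\hU$.
\end{lem}

\begin{proof}
Both claims are identities over the ring generated over $\Z$ by generic coefficients of the $Q_{ij}$ and the inverses of the extreme ones. So we may assume that the characteristic is zero. After symmetrizing, the factor of a block of size $n$ becomes $\frac1{n!}\prod_{a<b}(z_a-z_b)^2$. In this form \eqref{E:psi} is compatible with the shuffle product, which proves the first claim.

Now evaluate $\psi$ on $x(\ad\vp)x'$, where $\vp$ lies in the localization of $\cI_k(P)$ and $P=P^l_{ij}$. Take first the residues in the variables of $x$ and $x'$. By homogeneity this leaves a Laurent polynomial in the variables $z,w$ of $\vp$. Summing over the subsets of $z$-variables placed to the right of the $w$-block, we get
\[
\Res\Big(H(z,w)\,\vp\prod_{a<b}(z_a-z_b)\prod_a\de_P(z_a)\Big).
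\]
Here $H$ is a Laurent polynomial, and $\de_P(z)$ is the difference of the expansions of $1/P(z)$ at $\infty$ and at $0$. Since $P(z)\de_P(z)=0$, this vanishes by Lemma~\ref{L:gr}(4).
\end{proof}

For $g\in S_\be$ and $x\in\hU_\be$ put
\[
\Psi^\la_g(x)=\psi\Big(g\prod_aP_{i_a}(z_a)^{-1}\cdot x\Big)\in A(\la),\qquad
\psi^\la_g(x)=\psi\Big(g\prod_az_a^{-\la_{i_a}}\cdot x\Big)\in\kk .
\]
We expand $1/P_i$ at infinity, and only finitely many terms contribute by homogeneity. For homogeneous $g$ and $x$,
\begin{equation}\label{E:deg}
\deg\Psi^\la_g(x)=\deg x+\deg g-d(\la,\be),\qquad d(\la,\be):=(\la,\be)-\tfrac12(\be,\be).
\end{equation}
The form $\Psi^\la_g$ vanishes on $\hU\,\cI(P_i)$. Indeed, by Lemma~\ref{L:gr}(4) the integrand is then a sum of terms in which some variable of the last block has only nonnegative exponents. Thus $\Psi^\la_g$ induces an $A(\la)$-linear form on $\M(\la)_\be$, and $\psi^\la_g\in\hM(\la)_\be^*$.

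\subsection{Currents}

\begin{lem}\label{L:smooth}
Given $\xi\in\hM(\la)$, $i$ and $k\geq 1$, the space $F_k^N\subset\hG^i_k$ annihilates $\xi$ for large $N$.
\end{lem}

\begin{proof}
For $\xi=v$ take $N=\la_i$ and use Lemma~\ref{L:gr}(2). Let $\xi=y\xi'$ with $y\in\hG^j_l$, and assume the lemma for $\xi'$. The case $j=i$ follows from commutativity, so let $j\neq i$. Choose $N$ such that $F^N_k\subset\hG^i_k$ and $F^N_l\subset\hG^j_l$ annihilate $\xi'$.

Let $R=\prod_{a,b}Q_{ij}(z_a,w_b)$. By \eqref{E:hopf} and Lemma~\ref{L:gr}(2), $(R\vp)[i^k,j^l]=(R\vp)[j^l,i^k]$ in $\hU$ for all $\vp$. Hence the map $\theta(x\T y')=xy'\xi'$ vanishes on $R\cdot(F^N_k\T\hG_l)$, as well as on $\hG_k\T F^N_l$. Write $R=c(z_1\cdots z_k)^e-R'$, where $c\ne0$ and $R'$ vanishes at $w=0$. For $x\in F^N_k$,
\[
\theta\big(c^s(z_1\cdots z_k)^{es}\cdot(x\T y)\big)=\theta\big(R'^s\cdot(x\T y)\big).
\]
The right side is zero for some $s$ independent of $x$. So $F_k^{N+es}\xi=0$.
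\end{proof}

Let $E_+^{(k)}(u)$ be the expansion of $1/D_k(u)$ at $\infty$, and $E^{(k)}_-(u)$ the expansion of $(-1)^k/D_k(u)$ at $0$. In color $i$ define the \emph{current}
\[
E_i^{(k)}(u)=\sum_pE_-^{(k-p)}(u)E_+^{(p)}(u)=\sum_{\mathbf r=\{r_1,\dots,r_k\}}m_{\mathbf r}\,u^{-r_1-\dots-r_k-k}.
\]
By Lemma~\ref{L:smooth} it maps $\hM(\la)$ to $\hM(\la)((u))$. We have
\begin{equation}\label{E:cur}
\Delta E^{(k)}=\sum_pE^{(p)}\T E^{(k-p)},\qquad g\cdot E^{(k)}(u)=g(u,\dots,u)E^{(k)}(u)\quad(g\in\Ga_k).
\end{equation}
The first formula holds for $E_\pm$ too. For auxiliary variables $y_a$ we also have
\begin{equation}\label{E:exp}
\sum_{k_1,\dots,k_n}\prod_{a=1}^ny_a^{k_a}E_i^{(k_a)}(w_a)=\sum_{\mathbf r}m_{\mathbf r}\prod_{s\in\mathbf r}p_s,\qquad p_s=\sum_ay_aw_a^{-s-1}.
\end{equation}

\begin{lem}\label{L:local}
The following hold in $\hM(\la)$.
\begin{enumerate}
\item $u^{\la_i}E^{(k)}_i(u)v$ is a power series in $u$.
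\item Currents of the same color commute. For $i\ne j$,
\[
Q_{ij}(u,w)^{\min(k,l)}\,[E_i^{(k)}(u),E_j^{(l)}(w)]=0.
\]
\item The coefficients of the series $E^{(k_1)}_{i_1}(w_1)\cdots E^{(k_r)}_{i_r}(w_r)v$ span $\hM(\la)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $u^{\la_i}E^{(p)}_+(u)$ is a polynomial in $u$ modulo $\cI(u^{\la_i})$.

(2) The first claim is the commutativity of $\hG$. Let $P=P^l_{ij}$ and $y\in\hG^j_l$, and put $y(u)=P(u)\cdot y$. By \eqref{E:hopf},
\begin{align*}
E_i^{(k)}(u)\,y(u)&=\sum_{a+p+b=k}E_-^{(a)}\,\ad\big(E_+^{(p)}\big)(y(u))\,E_+^{(b)},\\
y(u)\,E_i^{(k)}(u)&=\sum_{a+p+b=k}E_-^{(a)}\,\ad\big((-1)^pE_-^{(p)}\big)(y(u))\,E_+^{(b)}.
\end{align*}
The middle factors are $\ad((P/D_p)\cdot y)$, with $P/D_p$ expanded at $\infty$ and at $0$ respectively. Modulo $\cI_p(P)$ this fraction is a polynomial, so the two factors agree in $\hU$. Thus $y(u)$ commutes with $E_i^{(k)}(u)$. Apply this to each monomial of $E_j^{(l)}(w)$ and sum. The sums are finite on every vector by Lemma~\ref{L:smooth}. By \eqref{E:cur} we get the claim with exponent $l$, and by symmetry with exponent $k$.

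(3) Any finite set of the linear forms $p_s$ in \eqref{E:exp} is independent once $n$ is large. Hence the coefficients of \eqref{E:exp} span each homogeneous component of $\hG_k/F^N_k$. Now use Lemma~\ref{L:smooth} and induction on the weight.
\end{proof}

\subsection{The filtration by partitions}
Let $\mu=(\mu^i)_{i\in I}$ be a multipartition of $\be$, so that $|\mu^i|=\be_i$. List its parts as $k_1,\dots,k_r$, with colors $i_1,\dots,i_r$, and put $r(\mu)=r$. The \emph{correlation function} of $\tau\in\hM(\la)^*_\be$ is
\[
\Phi_\mu(\tau)=\tau\big(E^{(k_1)}_{i_1}(w_1)\cdots E_{i_r}^{(k_r)}(w_r)v\big)\in\kk((w_1))\cdots((w_r)).
\]
Multiply it by $\prod_aw_a^{\la_{i_a}}$ and by $Q_{i_ai_b}(w_a,w_b)^{\min(k_a,k_b)}$ for all $a<b$ with $i_a\ne i_b$. By Lemma~\ref{L:local}(2) the result does not depend on the order of the currents. By Lemma~\ref{L:local}(1) it is then a power series in every variable, and by homogeneity it is a polynomial. So $\Phi_\mu(\tau)$ is a rational function, independent of the order of the parts. By Lemma~\ref{L:local}(3), these functions determine $\tau$.

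Let $S_\mu\subset\kk[w_1,\dots,w_r]$ consist of the invariants under permutations of parts of equal size and color. It is an $S_\be$-module by substituting each $w_a$ exactly $k_a$ times. Put
\[
\Pi^\la_\mu=\prod_aw_a^{-\la_{i_a}}\prod_{a<b}\om_{i_ai_b}(w_a,w_b)^{\min(k_a,k_b)} .
\]
The \emph{columns} of $\mu$ are the nonzero weights $\ga_t=\sum_{k_a\ge t}\al_{i_a}$, $t=1,\dots,s$. Fix a total order $\succ$ refining dominance in each color, and set
\[
\mathcal F_\mu=\{\tau\in\hM(\la)^*_\be:\Phi_\nu(\tau)=0\text{ for all }\nu\succ\mu\}.
\]
Finally, for $\tau\in\hM(\la)^*$ and $\tau'\in\hM(0)^*$, the product $\tau\tau'=(\tau\T\tau')\Delta$ lies in $\hM(\la)^*$ by Lemma~\ref{L:gr}(3).

\begin{prop}\label{P:filt}
The $\mathcal F_\mu$ form a filtration of $\hM(\la)^*_\be$ by $S_\be$-submodules, and $\Phi_\mu$ identifies the $\mu$-th subquotient with $\Pi^\la_\mu S_\mu$. The space $\hM(\la)^*_\be$ is spanned by the products
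\begin{equation}\label{E:prod}
\psi^\la_{g_1}\psi^0_{g_2}\cdots\psi^0_{g_s},\qquad g_t\in S_{\ga_t},
\end{equation}
where $\ga_1,\dots,\ga_s$ are the columns of a multipartition of $\be$.
\end{prop}

\begin{proof}
The map $\Phi_\mu$ is $S_\be$-linear by \eqref{E:cur}. Let $\tau\in\mathcal F_\mu$. To show that $\Phi_\mu(\tau)\in\Pi_\mu^\la S_\mu$, take two parts $k\ge l$ of the same color, with variables $w,w'$. We must prove divisibility by $(w-w')^{2l}$.

Place the two currents next to each other. Replace $(k,l)$ by every pair $(k',l')$ with the same sum, multiply by $y^{k'}y'^{l'}$, and add the resulting correlation functions. Let $H$ be the coefficient of a fixed monomial in the remaining variables. By \eqref{E:exp}, $H$ is a polynomial in the forms $yw^{n}+y'w'^{n}$, $n\in\Z$. Hence $H\in B[p,p']$, where $B=\kk[w^{\pm1},w'^{\pm1}]$, $p=y+y'$ and $p'=yw+y'w'$.

The terms with $\min(k',l')<l$ correspond to multipartitions strictly dominating $\mu$, so they vanish. Thus $(yy')^l$ divides $H$. Over the fraction field of $B$, it follows that $H$ is divisible by
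\[
(p'-w'p)^l(p'-wp)^l=(-1)^l(w-w')^{2l}(yy')^l .
\]
This polynomial is monic in $p'$, so the quotient lies in $B[p,p']$. This proves the divisibility.

Conversely, \eqref{E:psi} shows that $\Phi_\nu(\psi^\la_g)$ equals $g\,\Pi^\la_\nu$ if all parts of $\nu$ are $1$, and vanishes otherwise. Let $\tau$ be the product \eqref{E:prod} attached to $\mu$. By \eqref{E:cur}, $\Phi_\nu(\tau)$ is a sum over $0$--$1$ matrices, one for each color, with row sums $\nu$ and column sums $\ga_t$. Such matrices exist only if $\mu$ dominates $\nu$, and they are unique if $\nu=\mu$. Hence $\tau\in\mathcal F_\mu$ and
\[
\Phi_\mu(\tau)=\Pi^\la_\mu\prod_tg_t(w_a:k_a\ge t).
\]
The symmetric polynomials in these nested sets of variables generate the ring $S_\mu$. So the products fill the $\mu$-th subquotient, and both assertions follow.
\end{proof}

\section{Global Weyl modules}\label{S:weyl}

We first prove that $U$ embeds in $\hU$ and deduce the structure of $M(\la)$ and $\M(\la)$. Then we identify these modules with Weyl modules when $\kk=\C$.

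\subsection{The localization theorem}
We use the theorem of Milnor and Moore \cite[Theorem~4.4]{MM}: a connected graded Hopf algebra over a field is free over any graded Hopf subalgebra. Let $U'$ be the image of $U$ in $\hU$. Lifting a homogeneous basis of $\hM(0)$ then gives an isomorphism of graded right $U'$-modules
\begin{equation}\label{E:MM}
\hU\simeq\hM(0)\T U' .
\end{equation}

\begin{thm}\label{T:loc}
The map $U\to\hU$ is injective.
\end{thm}

\begin{proof}
Let $K$ be the kernel, and suppose that $\be$ is minimal with $K_\be\ne0$. Since $U_{k\al_i}=\Ga_k$, at least two colors occur in $\be$. Write $S=S_\be$, let $\fm$ be its augmentation ideal, and abbreviate $\Tor_p(N)=\Tor^S_p(\kk,N)$ and $\Ext^p(N)=\Ext_S^p(\kk,N)$. The Koszul complex shows that $\Tor_p(N)^*=\Ext^p(N^*)$ for graded $N$.

\emph{Step 1: reduction to $\Tor_2$.} Put $V=\hM(0)_\be$ and $Z=(\hU\T_UU_+)_\be$. By \eqref{E:MM}, $\hU\T_UU_+\simeq\hM(0)\T(U_+/KU_+)$. By minimality of $\be$, multiplication gives an exact sequence of $S$-modules
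\[
0\to K_\be\to Z\to\hU_\be\to V\to0 .
\]
Let $Z'$ be the image of $Z$. The element $\pi_\be\in\fm$ is invertible on $\hU_\be$. Hence $\Tor_\bullet(\hU_\be)=0$ and $\Tor_1(Z')\simeq\Tor_2(V)$.

As $\be$ has two or more colors, $U_\be$ is spanned by products of elements of smaller weight. So $Z$ is a quotient of $\bigoplus_{\ga\ne0}\hU_\ga\T U_{\be-\ga}$. On each summand $\pi_\ga$ is invertible. It is also nilpotent modulo $\fm$, because $S_\ga\T S_{\be-\ga}$ is finite over $S$. Hence $Z=\fm Z$, and we get an exact sequence
\[
\Tor_1(Z)\to\Tor_1(Z')\to K_\be/\fm K_\be\to0 .
\]
The graded module $K_\be$ is finitely generated. By Nakayama's lemma, we reach a contradiction if the first arrow is onto.

\emph{Step 2: three or more colors.} The ring $S_\mu$ is a polynomial ring in $r(\mu)$ variables and is finite over $S$. Therefore
\begin{equation}\label{E:depth}
\Ext^p(S_\mu)=0\quad\text{for }p<r(\mu).
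\end{equation}
If $\be$ has at least three colors, then $r(\mu)\ge3$ for all $\mu$. Proposition~\ref{P:filt} gives $\Ext^2(V^*)=0$, so $\Tor_1(Z')=0$.

\emph{Step 3: a model for two colors.} It remains to treat $\be=k\al_i+l\al_j$ with $k\ge l\ge1$. Regard $C=\Ga^j_l$ and $\hC=\hG^j_l$ as rings under the pointwise product. Let $C'=F^0_l\subset\hC$ and $P=P^l_{ij}$. Let $\widehat\cI$ be the part of $\hG^i\T_{\Ga^i}\cI(P)$ with $k$ variables of color $i$. Since $\hG$ is free over $\Ga$, Lemma~\ref{L:gr}(1) shows that $\widehat\cI$ is a direct summand of the $C$-module $\hG^i_k\T C$. Consider the $S$-modules
\[
Y_0=\hG^i_k\T\hC,\qquad Y'=\hG^i_k\T C',\qquad Y''=\widehat\cI\T_C\hC,\qquad Y=Y_0/(Y'+Y'').
\]
Then $Y'\cap Y''=\widehat\cI\T_CC'$.

We claim that multiplication $Y_0\to\hU_\be$, restricted to $Y'+Y''$, lifts to an $S$-linear map into $Z$. All maps below are built from the Hopf operations, so they are $S$-linear.

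The space $C'$ is the weight $l\al_j$ part of $\hG^j\T_{\Ga^j}\Ga^j_+$. On $Y'$ we may therefore use the lift
\[
\ell'(x\T y'y'')=xy'\T y'',\qquad y'\in\hG^j,\quad y''\in\Ga^j_+ .
\]
For $x\in\Ga^i$ and $y\in\hC$ put
\[
\ell(x\T y)=\sum\ad(x_{(1)})(y)\T\big(x_{(2)}-\varepsilon(x_{(2)})\big)\in\hU\T_UU_+,
\]
where $\varepsilon$ is the counit. Its image in $\hU$ is $xy-\ad(x)y$. So $\ell$ lifts multiplication on $\cI(P)\T_C\hC$. For $x\in\Ga^i$ and $\vp\in\Ga^i\T\hC$, formula \eqref{E:hopf} gives
\[
\ell(x\vp)=x\,\ell(\vp)+\sum\ad(x_{(1)})(\ad\vp)\T\big(x_{(2)}-\varepsilon(x_{(2)})\big).
\]
Thus $\ell$ is $\Ga^i$-linear on $\cI(P)\T_C\hC$, and it extends $\hG^i$-linearly to a lift on $Y''$.

We check that the two lifts agree on $Y'\cap Y''$. By $\hG^i$-linearity it suffices to treat $\vp\cdot(1\T y'y'')$, with $\vp\in\cI(P)$, $y'\in\hG^j_{l'}$, $y''\in\Ga^j_{l''}$ and $l''>0$. On pure tensors, \eqref{E:hopf} gives
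\[
(\ell'-\ell)(x\T y'y'')=\sum\ad(x_{(1)})(y')\T\ad(x_{(2)})(y'').
\]
So the difference on our element is $(\ad\T\ad)\big(\Delta\vp\cdot(y'\T y'')\big)$, where $\Delta$ splits the variables of color $i$. Apply Lemma~\ref{L:gr}(3) to $P=P^{l'}_{ij}P^{l''}_{ij}$. In each resulting term, either the first factor is a relation of $\hU$ or the second is a relation of $U$. This proves the claim.

The claim gives a map $Y\to V$, and it shows that the composite
\[
\Tor_2(Y)\to\Tor_2(V)\simeq\Tor_1(Z')
\]
factors through $\Tor_1(Y'+Y'')\to\Tor_1(Z)$. It remains to prove that $\Tor_2(Y)\to\Tor_2(V)$ is onto, that is, that $\Ext^2(V^*)\to\Ext^2(Y^*)$ is injective.

\emph{Step 4: the top correlation function.} Let $\mu=((k),(l))$ and $N=Q_{ij}(u,w)^{-l}\,\kk[u,w]$. Every other multipartition of $\be$ has at least three parts. By Proposition~\ref{P:filt} and \eqref{E:depth}, the surjection $\Phi_\mu:V^*\to N$ is injective on $\Ext^2$. So it suffices to factor $\Phi_\mu$ through $Y^*$.

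Each $y\in\hC$ is annihilated modulo $C'$ by all elements of $C$ of large degree, and each $G_p(P)$ is finite over $C$. Hence $F^n_k\T y$ vanishes in $Y$ for large $n$. Also $E_j^{(l)}(w)\equiv E^{(l)}_-(w)$ modulo $C'$. So for $\si\in Y^*$ the series
\[
\si\big(E^{(k)}_i(u)\T E_j^{(l)}(w)\big)\in\kk((u))[[w]]
\]
is defined. It depends $S$-linearly on $\si$ by \eqref{E:cur}, and it equals $\Phi_\mu$ on $V^*$. Multiplying it by $Q_{ij}(u,w)^l$ amounts to multiplying the argument of $\si$ by $P(u)$. Since $P(u)E_+^{(p)}(u)$ is a polynomial modulo $\cI(P)$, the result is a power series in $u$ and $w$. By homogeneity it is a polynomial. So the series lies in $N$, as required.
\end{proof}

\subsection{Structure theorems}

\begin{thm}\label{T:struct}
Let $\kk$ be any field.
\begin{enumerate}
\item $\hM(\la)\simeq\hM(0)\T M(\la)$ as spaces graded by weight and degree.
\item $M(\la)_\be$ is finite-dimensional, and every linear form on it is $\psi^\la_g$ for some $g\in S_\be$.
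\item $\M(\la)_\be$ is a free $A(\la)$-module of rank $\dim M(\la)_\be$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from \eqref{E:MM} and Theorem~\ref{T:loc}. In particular $M(\la)$ embeds in $\hM(\la)$. So $M(\la)^*_\be$ is spanned by the restrictions of the products \eqref{E:prod}. A form $\psi^0_g$ of nonzero weight vanishes on $U$, and $\Delta U\subset U\T U$. Hence every product with $s\ge2$ restricts to zero, and only the $\psi_g^\la$ remain. By \eqref{E:deg}, the degrees in $M(\la)_\be$ lie between $0$ and $d(\la,\be)$. This proves (2).

Choose homogeneous $x_p\in U_\be$ giving a basis of $M(\la)_\be$. They generate $\M(\la)_\be$ by the graded Nakayama lemma. By (2) there are $g_p$ with $\psi^\la_{g_p}(x_{p'})=\de_{pp'}$. The matrix $\Psi^\la_{g_p}(x_{p'})$ becomes the identity when all $c_{i,r}$ are set to zero, so its determinant is nonzero. Thus the $x_p$ are independent over $A(\la)$.
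\end{proof}

\subsection{Identification with Weyl modules}\label{SS:lie}
Let $\kk=\C$. We identify $\vp\in\Ga^i_1$ with $f_i(\vp)$.

First take $\fsl_2\T\C[t]$, and let $P\in C[u]$ be as in Lemma~\ref{L:gr}. Let $e(\vp)$ act on $C$ by zero, and $h(\vp)$ by $\sum_{P(z)=0}\vp(z)$. The induced module is $\Ga\T C$. The next lemma restates results of \cite{CP}.

\begin{lem}\label{L:sl2}
The submodule of $\Ga\T C$ generated by $f(1)^{m+1}\T C$ is $\cI(P)$.
\end{lem}

\begin{proof}
We may assume that $P$ is the universal monic polynomial. For a vector $v$ killed by all $e(\vp)$, Garland's identity \cite[Lemma~1.3]{CP} reads
\begin{equation}\label{E:garland}
\frac{e(t)^s}{s!}\,\frac{f(1)^{k+s}}{(k+s)!}\,v=(-1)^s\,[u^{-k-s}]\;E_+^{(k)}(u)\exp\Big(-\sum_{r>0}\frac{h(t^r)}{ru^r}\Big)v .
\end{equation}
On $C$ the exponential acts as $u^{-m}P(u)$. Taking $k+s>m$, we see that the submodule contains the elements \eqref{E:gen}. It is stable under $C$ and the $h(t^r)$, hence under pointwise multiplication by power sums. So it contains $\cI(P)$.

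The quotient by $\cI(P)$ is free of rank $2^m$. At every point where $P$ has distinct roots, the quotient by the submodule maps onto a tensor product of $m$ two-dimensional evaluation modules. So the two quotients coincide.
\end{proof}

\begin{prop}\label{P:weyl}
There is a triangular decomposition $\fL=\fL_-\oplus\fL_0\oplus\fL_+$ in which $\mathrm U(\fL_-)=U$ and the $h_i(t^r)$ form a basis of $\fL_0$. Moreover $\W(\la)\simeq\M(\la)$ and $W(\la)\simeq M(\la)$.
\end{prop}

\begin{proof}
Impose only the first two lines of the relations of $\fL$. As in \cite[Theorem~1.2]{Kac}, we get a triangular decomposition with free outer parts. The span of the $[f_i(\vp),f_i(\chi)]$ is stable under $\fL_0$ and is killed by all $e_j(\vp')$. So it generates an ideal inside the negative part, and likewise on the positive side. After imposing the third line, the negative part has enveloping algebra $T$.

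Let $\mathcal R$ be the span of the $\ad\vp$ with $\vp\in\cI(P^1_{ij})$, for fixed $i\neq j$. The algebra $\fL_0$ acts on $T_\be$ through $S_\be$, so it preserves $\mathcal R$. The map $\ad$ on $\Ga^i\T\C[w]$ is a homomorphism from the induced module of Lemma~\ref{L:sl2} for the $i$-th copy of $\fsl_2\T\C[t]$. Hence $\mathcal R$ is the submodule for this copy generated by the Serre elements.

The $e_{i'}(\chi)$ with $i'\ne i,j$ kill $\mathcal R$. So do the $e_j(\chi)$, because $[e_j(\chi),\ad(x)f_j(y)]=\ad(x)h_j(\chi y)$. This vanishes for $x\in\Ga^i_k$ with $k\ge2$. For $k=1$ the element $\vp$ is a multiple of $Q_{ij}(z,w)$, and $\kappa_{ji}$ sums it over the roots $w$ of $Q_{ij}(z,w)$, giving zero.

Therefore the Serre elements and the spaces $\mathcal R$ generate the same ideal, and it lies in the negative part. The positive side is symmetric. Finally $\Ga^j$ is generated by $\Ga^j_1$, so Lemma~\ref{L:gr}(3) derives all of \eqref{E:rel} from the case $l=1$. Thus $\mathrm U(\fL_-)=U$.

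By \eqref{E:garland} with $k=0$, $\mathrm U(\fL_0)$ acts on $v\in\W(\la)$ through $A(\la)$, with $h_i(\vp)\mapsto\sum_{P_i(z)=0}\vp(z)$. So $\W(\la)$ is a quotient of the induced module $U\T A(\la)$. The $e_i(1)$ and $f_i(1)$ are locally nilpotent on $\W(\la)$, so $f_i(1)^{\la_i+1}$ kills all of $A(\la)v$. By Lemma~\ref{L:sl2}, the spaces $f_i(1)^{\la_i+1}\T A(\la)$ generate the submodule $\sum_iU\,\cI(P_i)$. This gives $\W(\la)\simeq\M(\la)$. Setting $c_{i,r}=0$ gives the local statement.
\end{proof}

\subsection{Tensor products}

\begin{prop}\label{P:tensor}
$W(\la+\la')$ and $W(\la)\T W(\la')$ have the same weight multiplicities.
\end{prop}

\begin{proof}
Let $N'$, $N''$, $N$ be the specializations of $\M(\la)$, $\M(\la')$, $\M(\la+\la')$ at the polynomials $u^{\la_i}$, at $(u-1)^{\la'_i}$, and at their products. By Theorem~\ref{T:struct}(3) it suffices to compare $N$ with $N'\T N''$. Fix $\be$ and work in weights $\le\be$.

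The weight spaces are finite-dimensional $S_\ga$-modules. Hence there is a polynomial $\theta=t^n\theta''$, with $\theta''(0)\ne0$, such that all $f_i(\theta\vp)$ act as zero on the three modules. We take $n$ large and $\theta''$ divisible by all $(t-1)^{\la_i'}$. Choose $\epsilon\equiv1\bmod t^n$ with $\epsilon\equiv0\bmod\theta''$. Put $f'_i(\vp)=f_i(\epsilon\vp)$ and $f''_i(\vp)=f_i((1-\epsilon)\vp)$.

The polynomial $Q_{ij}(z,w)$ is invertible modulo $(z^n,\theta''(w))$. By \eqref{E:rel} with $k=l=1$, the $f'$ therefore commute with the $f''$. The $f''$ kill the generator of $N'$ and the $f'$ kill that of $N''$, so they act as zero on these modules. Thus $v\T v$ generates $N'\T N''$. By Lemma~\ref{L:gr}(3), $N$ maps onto $N'\T N''$.

Conversely, the substitution $x\mapsto x'$ replacing $f$ by $f'$ is multiplication by $\prod_a\epsilon(z_a)$, so it preserves \eqref{E:rel}. On $N_{k\al_i}$ it projects onto the component at $z=0$. There $D_k$ is coprime to $u-1$, so it divides $u^{\la_i}$. Hence $x'v=0$ in $N$ for $x\in\cI(u^{\la_i})$. The same reasoning applies to $f''$. So $xv\T yv\mapsto x'y''v$ is a well-defined surjection $N'\T N''\to N$.
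\end{proof}

This completes the proof of Theorem~\ref{T:A}.

\section{$q$-Whittaker functions}\label{S:whitt}

We now read off characters from the filtration by partitions. A vector of weight $\be$ and degree $n$ in $U$, $M(\la)$ or $\hM(\la)$ contributes $q^nX^{-\be}$. Thus $\ch W(\la)=X^\la\ch M(\la)$.

\subsection{Characters of Weyl modules}
Iterating \eqref{E:rec} gives
\begin{equation}\label{E:ferm}
\Om_\la=\sum_{\ga_1\ge\ga_2\ge\cdots}q^{(\la,\ga_1)}\prod_{t\ge1}\frac{q^{-(\ga_t,\ga_t)/2}X^{-\ga_t}}{(q^{-1})_{\ga_t-\ga_{t+1}}},
\end{equation}
summed over the decreasing sequences in $\N[I]$ that are eventually zero.

\begin{thm}\label{T:whitt}
Over any field, $\ch M(\la)=\Om_\la/\Om_0$ and $\ch\M(\la)=\ch M(\la)/(q)_\la$.
\end{thm}

\begin{proof}
The sequences in \eqref{E:ferm} are the columns of multipartitions $\mu$. By \eqref{E:deg}, the product \eqref{E:prod} is supported in degree
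\[
(\la,\ga_1)-\tfrac12\sum_t(\ga_t,\ga_t)-\sum_t\deg g_t .
\]
The Hilbert series of $S_\mu$ is $\prod_t1/(q)_{\ga_t-\ga_{t+1}}$. So Proposition~\ref{P:filt} gives $\ch\hM(\la)=\Om_\la$, with coefficients expanded in $q^{-1}$. Now apply parts (1) and (3) of Theorem~\ref{T:struct}.
\end{proof}

\subsection{Root multiplicities}
Suppose that the Cartan matrix is symmetric. Let $\mathsf A_\be(q)$ be the Kac polynomial of a quiver with $-a_{ij}$ edges between $i$ and $j$. It counts the absolutely indecomposable representations of dimension $\be$ over $\mathbb F_q$.

\begin{cor}\label{C:kac}
The root space $\fL_{-\be}$ has graded dimension $\mathsf A_\be(q)/(1-q)$.
\end{cor}

\begin{proof}
Expand Theorem~\ref{T:whitt} at $q=0$ and let all $\la_i$ tend to infinity. Then $\Om_\la\to1$ and $\ch M(\la)\to\ch U$, so $\ch U=1/\Om_0$. Hua's formula \cite{Hua} states that the sum \eqref{E:ferm} for $\la=0$ equals the plethystic exponential $\Exp\big(\sum_{\be\ne0}\mathsf A_\be(q)X^{-\be}/(q-1)\big)$. The claim follows from the PBW theorem.
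\end{proof}

\section{Centers of cyclotomic quiver Hecke algebras}\label{S:klr}

In this section $\kk$ is again arbitrary. We map $M(\la)$ onto the cocenters and then apply Theorem~\ref{T:struct}(2).

\subsection{Quiver Hecke algebras}
We recall some facts from \cite{KL,R}. Let $\nu=(\nu_1,\dots,\nu_n)$ run over the sequences of colors of weight $\be$. The algebra $R_\be$ is generated by idempotents $e(\nu)$, dots $z_a$ and crossings $\si_a$. It acts faithfully on $\mathrm{Pol}=\bigoplus_\nu\kk[z_1,\dots,z_n]e(\nu)$. A crossing of equal colors acts as a divided difference. A crossing of colors $i\ne j$ exchanges the two strands and their variables, and in one of the two directions it also multiplies by $Q_{ij}$. Either direction may be chosen.

The elements $\si_we(\nu)$, for permutations $w$ with fixed reduced expressions, form a basis over $\kk[z]$. In the associated graded algebra for the length filtration, the crossings satisfy the braid relations, square to zero and permute the dots. The subalgebra $S_\be$ is central. The algebra $R_{k\al_i}$ is the nil-Hecke algebra $\mathrm{End}_{\Ga_k}(\kk[z_1,\dots,z_k])$. We fix in it an idempotent $e_k$ of degree zero with image $\Ga_k$.

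The cyclotomic quotient $R^\la_\be$ is defined by the relations $z_n^{\la_{\nu_n}}e(\nu)=0$. We halve the usual grading, so that a dot of color $i$ has degree $d_i$. We use two theorems.
\begin{itemize}
\item $R^\la_\be\ne0$ if and only if $\la-\be$ is a weight of the irreducible $\fg$-module of highest weight $\la$ \cite{KK}.
\item $R^\la_\be$ is a finite-dimensional symmetric algebra, with a symmetrizing form supported in degree $d(\la,\be)$ \cite[Proposition~3.10]{SVV}.
\end{itemize}

\subsection{Cocenters}
Write $\Tr R=R/[R,R]$. Concatenation makes $\bigoplus_\be\Tr R_\be$ an algebra. The matrix trace identifies $\Tr R_{k\al_i}$ with $\Ga_k$, sending $[ge_k]$ to $g$. Concatenation then becomes the trace of the ring extension $\Ga_{k+k'}\subset\Ga_k\T\Ga_{k'}$, which is the shuffle product. We obtain a graded homomorphism $T\to\bigoplus_\be\Tr R_\be$, linear over the rings $S_\be$.

\begin{prop}\label{P:cocenter}
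This homomorphism induces surjections $M(\la)_\be\to\Tr R^\la_\be$.
\end{prop}

\begin{proof}
\emph{Surjectivity.} We show by induction on the length of $w$ that the class of $x=f(z)\si_we(\nu)$ is in the image. If $w\nu\ne\nu$, then $x$ is a commutator. Let $s$ be a simple reflection such that $sws\ne w$ and $sws$ is not longer than $w$. Then some reduced expression of $w$ begins or ends with $s$, and we move that crossing to the other end. Modulo commutators and shorter terms, this replaces $w$ by $sws$ if the lengths agree, and gives zero otherwise.

By \cite[Theorem~3.2.9]{GP}, such moves lead to an element of minimal length in the conjugacy class of $w$. Such an element is a product of distinct simple reflections, so its cycles are intervals, and $\nu$ is constant on them. Then $x$ lies in a concatenation of nil-Hecke algebras, and its class is in the image.

\emph{The relations \eqref{E:rel}.} Let $\be=k\al_i+l\al_j$ and $P=P^l_{ij}$. Let $\epsilon_p=e_p\T e_l\T e_{k-p}$ be the idempotent on the colors $i^pj^li^{k-p}$. Write $z_1,\dots,z_k$ for the dots of color $i$. An element of $\epsilon_p\mathrm{Pol}$ is symmetric in the first $p$ and in the last $k-p$ of them. We record it as the family $(f_A)$ of its conjugates, indexed by the $p$-subsets $A\subset\{1,\dots,k\}$. Fix $r\ge0$ and define
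\[
(df)_B=\sum_{a\in B}\frac{z_a^rP(z_a)\,f_{B\setminus a}}{\prod_{c\in B\setminus a}(z_a-z_c)},\qquad
(hf)_A=\sum_{b\notin A}\frac{f_{A\cup b}}{\prod_{c\notin A\cup b}(z_b-z_c)}.
\]
Up to sign, each operator moves one $i$-strand across all $j$-strands and then applies a chain of divided differences. In $d$ the crossings supply the factor $P$, and $r$ dots are added. So the components of $d$ and $h$ lie in $\epsilon_{p+1}R_\be\epsilon_p$ and $\epsilon_pR_\be\epsilon_{p+1}$.

In $((hd+dh)f)_A$, the term $f_{(A\setminus a)\cup b}$ with $a\in A$, $b\notin A$ occurs twice. Its two coefficients differ only in the denominators $z_a-z_b$ and $z_b-z_a$, so they cancel. The coefficient of $f_A$ is the element $\vp_r$ of \eqref{E:gen}. Thus $hd+dh=\vp_r$. Since $[hd\,\epsilon_p]=[dh\,\epsilon_{p+1}]$, the sum $\sum_p(-1)^p[\vp_r\epsilon_p]$ telescopes to zero. This says that $\ad\vp_r$ maps to zero, and \eqref{E:rel} follows by $S_\be$-linearity.

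\emph{The cyclotomic relations.} For $P=u^{\la_i}$ we have $\vp_re_k=\pm\si_1\cdots\si_{k-1}z_k^{r+\la_i}e_k$ in $R_{k\al_i}$. Placed on the last $k$ strands, this element lies in the cyclotomic ideal.
\end{proof}

\subsection{The center conjecture}

\begin{thm}\label{T:center}
The map $M(\la)_\be\to\Tr R^\la_\be$ is an isomorphism, and $S_\be$ maps onto the center of $R^\la_\be$. The kernel of the latter map consists of the $g$ such that $\psi^\la_g$ vanishes on $U_\be$.
\end{thm}

\begin{proof}
Suppose that $R^\la_\be\ne0$, and let $\mathsf t$ be the symmetrizing form. Its pullback to $M(\la)_\be$ is nonzero and is supported in degree $d(\la,\be)$. By Theorem~\ref{T:struct}(2) and \eqref{E:deg}, we can rescale $\mathsf t$ so that the pullback is $\psi^\la_1$. Then the trace $x\mapsto\mathsf t(gx)$ pulls back to $\psi^\la_g$.

By Theorem~\ref{T:struct}(2), every linear form on $M(\la)_\be$ therefore comes from $\Tr R^\la_\be$. So the surjection of Proposition~\ref{P:cocenter} is bijective. If $c$ is central, then $x\mapsto\mathsf t(cx)$ is a trace, so it equals $x\mapsto\mathsf t(gx)$ for some $g\in S_\be$. Nondegeneracy of $\mathsf t$ gives $c=g$, and also the description of the kernel.

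It remains to show that $M(\la)_\be\ne0$ implies $R^\la_\be\ne0$. Neither condition depends on $\kk$ or the $Q_{ij}$, by Theorem~\ref{T:whitt} and \cite{KK}. So let $\kk=\C$. The weights of $W(\la)$ are invariant under the Weyl group, so we may assume that $\la-\be$ is dominant. Every connected component of the support of $\be$ contains an $i$ with $\la_i>0$. Otherwise the $f_i(\vp)$ from that component would commute with the other factors and kill $v$. By \cite[Proposition~11.2]{Kac}, $\la-\be$ is a weight of the irreducible module.
\end{proof}

A nonzero finite-dimensional graded quotient of $S_\be$ is local. Together with Theorem~\ref{T:whitt} and Proposition~\ref{P:weyl}, this proves Theorem~\ref{T:C}.

\subsection{Quiver varieties}
Let the Cartan matrix be symmetric, the $Q_{ij}$ standard and $\kk=\C$. Let $\fM_\be$ be the smooth quiver variety with dimension vector $\be$ and framing $\la$ \cite{Nak}. The Kirwan map $S_\be\to H^*(\fM_\be,\C)$ substitutes the Chern roots $z_{i,a}$ of the tautological bundles $V_i$. The odd cohomology vanishes, and Hausel's formula \cite{Ha} reads
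\begin{equation}\label{E:hausel}
\sum_{\be,n}\dim H^{2n}(\fM_\be)\,q^{d(\la,\be)-n}X^{-\be}=\Om_\la/\Om_0 .
\end{equation}

\begin{cor}\label{C:quiver}
The Kirwan map is onto. It induces an isomorphism of rings from the center of $R^\la_\be$ to $H^*(\fM_\be,\C)$.
\end{cor}

\begin{proof}
The two rings have the same dimension by \eqref{E:hausel} and Theorem~\ref{T:C}. So it suffices to show that $\psi^\la_g$ vanishes on $U_\be$ for every $g$ in the kernel of the Kirwan map. We use induction on $\be$, the case $\be=0$ being clear.

On $\fM_{\be-\al_i}$ there is the tautological complex $V_i\to N_i\to V_i$ of \cite{Nak}. Here $N_i=\mathcal O^{\la_i}\oplus\bigoplus_{j\ne i}V_j^{\oplus(-a_{ij})}$, and the first arrow is injective on fibers. On $\mathbb P(N_i/V_i)$ the second arrow gives a section of $\mathcal O(1)\T V_i$. Its zero locus maps to $\fM_\be$, by replacing $V_i$ with the preimage of $\mathcal O(-1)$ in $N_i$.

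Put $z=c_1(\mathcal O(-1))$. The class $g(z,V)$ vanishes on the zero locus, so its product with the Euler class $\pm\prod_a(z-z_{i,a})$ is zero. Multiply by $\vp(z)$ and push forward. The projective bundle formula shows that
\[
g'=\Res_z\frac{\vp(z)\,g\,\prod_a(z-z_{i,a})^2}{z^{\la_i}\prod_{j\ne i}\prod_b(z-z_{j,b})^{-a_{ij}}}\in S_{\be-\al_i},
\]
expanded at $z=\infty$, lies in the kernel of the Kirwan map. By \eqref{E:psi}, $\psi^\la_g(f_i(\vp)x)=\pm\psi^\la_{g'}(x)$. This vanishes by induction.
\end{proof}

\section{The $\widehat{\fsl}_2$-case}\label{S:A1}

We illustrate the results in the first imaginary weight. Let $I=\{0,1\}$, $a_{01}=a_{10}=-2$ and $\de=\al_0+\al_1$. Then $Q=Q_{01}$ is any quadratic form containing $z^2$ and $w^2$, and $S_\de=\kk[z,w]$.

\subsection{The root space}
The only relation in weight $\de$ says that $Q$ annihilates $[f_0,f_1]$. So $\fL_{-\de}\simeq\C[z,w]/(Q)$ has graded dimension $(1+q)/(1-q)$. The numerator is the Kac polynomial of the Kronecker quiver, as in Corollary~\ref{C:kac}.

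\subsection{The character}
In \eqref{E:ferm}, the coefficient of $X^{-\al_i}$ is $q^{\la_i}/(q-1)$ and that of $X^{-\de}$ is $q^{\la_0+\la_1+2}/(q-1)^2$. By Theorem~\ref{T:B}, the graded dimension of $W(\la)_{\la-\de}$ is
\[
\frac{q^{\la_0+\la_1+2}-q^2-q^{\la_0}-q^{\la_1}+2}{(q-1)^2}.
\]
For $(\la_0,\la_1)=(1,0)$ this is $1+q$. For the level two weight $(1,1)$ it is $2+2q+q^2$.

\subsection{The center}
Take $(\la_0,\la_1)=(1,1)$. The values of $\psi^\la_g$ are the residues of $g\,z^aw^b/(zwQ)$ in the two possible orders. For $|z|\gg|w|$ they all vanish exactly when $g\in(w,z^3)$. For $|w|\gg|z|$ they all vanish exactly when $g\in(z,w^3)$. By Theorem~\ref{T:center}, the center of $R^\la_\de$ is
\[
\kk[z,w]/(zw,z^3,w^3).
\]
Its Hilbert series $1+2q+2q^2$ is the reverse of the polynomial above, as the duality between center and cocenter requires.

\end{document}
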